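\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\whp}{{\bf whp}}
\newcommand{\E}{{\bf E}}
\newcommand{\cL}{{\cal L}}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{How tough must a digraph be to be Hamiltonian?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Deleting $s\geq1$ vertices from a Hamiltonian digraph cannot leave more than $s$ mutually unreachable vertices. We show that this necessary condition becomes sufficient when every cut satisfies it with a polylogarithmic factor to spare. Up to that factor, this proves a directed form of Chv\'atal's toughness conjecture. As an application we determine, again up to a polylogarithmic factor, how many random arcs make a digraph of given minimum degree and independence number Hamiltonian.
\end{abstract}

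\section{Introduction}
Bohman, Frieze and Martin \cite{BFM} took an arbitrary graph or digraph of linear minimum degree and showed that $O(n)$ random edges make it Hamiltonian \whp.\footnote{That is, with probability tending to 1 as $n\to\infty$.} For graphs they traced the need for so many edges to large independent sets. Aigner-Horev, Hefetz and Krivelevich \cite{AHK} sharpened this, and showed that more would follow from Chv\'atal's toughness conjecture. Underneath this work lies a deterministic question: which obstructions do the random edges have to destroy? We show that, if a polylogarithmic margin is allowed, there is only one kind, even for digraphs.

Our digraphs have no loops or parallel arcs, but may have 2-cycles. Paths and cycles are directed unless we say otherwise, and $\log$ means $\log_2$. The {\em width} $w(D)$ is the largest size of a set of vertices none of which can reach another. Call $D$ {\em $t$-tough} if
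$$|S|\geq t\cdot w(D-S)\qquad\mbox{whenever $D-S$ is not strongly connected.}$$
Deleting $S\neq\emptyset$ from a Hamilton cycle leaves at most $|S|$ paths, so every Hamiltonian digraph is 1-tough. Our main result is an approximate converse.

\begin{theorem}\label{th1}
There is an absolute constant $C$ such that every $(\log n)^C$-tough digraph on $n\geq 3$ vertices is Hamiltonian.
\end{theorem}

The width is at most the number of strong components, so the theorem also holds if toughness is defined by counting those.

If each edge of a graph is replaced by a 2-cycle, the width becomes the number of components and our definition becomes that of Chv\'atal \cite{Ch}. He conjectured that constant toughness makes a graph Hamiltonian. The constant must be at least $9/4$ \cite{BBV}, and toughness of order $\sqrt n$ is enough by the theorem of Chv\'atal and Erd\H{o}s \cite{CE}. Segal and Verstraete \cite{SV} recently found cycles of length $\Omega(n^{1/20})$ in 15-tough graphs. The closest result to ours is due to Christoph, Hunter and Sudakov \cite{CHS}, who showed that graphs of polylogarithmic toughness have a cycle of length $(1-o(1))n$. Theorem \ref{th1} gives a spanning cycle, and gives it in digraphs.

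For digraphs the closest work concerns Chv\'atal--Erd\H{o}s conditions. Jackson \cite{J} showed that high connectivity forces a Hamilton cycle when all vertex sets spanning no 2-cycle have bounded size; see \cite{AS,LN} for recent bounds and \cite{JO} for a survey. Let $\alpha$ be the ordinary independence number, the largest size of a set spanning no arc. Since $w(D-S)\leq\alpha$, Theorem \ref{th1} shows that strong connectivity $\alpha(\log n)^C$ is enough, even with no 2-cycles at all.

We now return to random arcs. Let $N^+(X)$ be the set of vertices that receive an arc from $X$ (it may meet $X$), and define $N^-(X)$ likewise. For a digraph $H$ with minimum in- and out-degree at least $\delta\geq1$ put
$$\rho(H)=\min_I\frac{\min\{|N^+(I)|,|N^-(I)|\}}{|I|}\geq\frac{\delta}{\alpha},$$
where $I$ ranges over the non-empty independent sets.

\begin{theorem}\label{th2}
Let $D=H+R$, where $H$ has $n$ vertices and $R$ consists of $m$ of its missing arcs, chosen at random.
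\begin{description}
\item[(a)] If $m\geq n(\log n)^{C+3}/\rho(H)$ then $D$ is Hamiltonian \whp. In particular, $m\geq(\alpha n/\delta)(\log n)^{C+3}$ is enough.
\item[(b)] For $1\leq\alpha\leq\delta\leq n/10$ there is an $H$ with these parameters such that if $m=o(\alpha n/\delta)$ then \whp\ $D$ is not Hamiltonian.
\end{description}
\end{theorem}

So digraphs behave differently from graphs. For a graph with minimum degree $cn$, $c$ fixed, and $\alpha<c^2n/2$, any $m\to\infty$ will do \cite[Theorem 2]{BFM}. For a dense digraph the number of arcs needed grows with $\alpha$.

The difficulty in Theorem \ref{th1} is that a tough digraph need not expand, and may be locally acyclic. For example, the $k$th power of a long cycle is $k$-tough and has no cycle shorter than $n/k$. Section \ref{cuts} shows that toughness nevertheless leaves few essentially different cuts, so that they can all be handled by a union bound. Section \ref{switches} finds small gadgets that merge two cycles. Theorem \ref{th1} is proved in Section \ref{ham} and Theorem \ref{th2} in Section \ref{random}.

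\section{Cuts in a tough digraph}\label{cuts}
Let
$$\ell=\lceil\log n\rceil,\qquad d=\ell^{25},\qquad \g=d^{-40},\qquad t=\g^{-4}=\ell^{4000}.$$
Until the end of Section \ref{ham}, $D$ is a $t$-tough digraph with vertex set $V$, it is not complete, and $n=|V|$ is large. Deleting all vertices but the ends of a missing arc shows that $n\geq t+2$. It suffices to prove that such a $D$ is Hamiltonian, because taking $C$ large leaves only complete digraphs when $n$ is small.

\begin{lemma}\label{reg}
$D$ has a spanning subdigraph $G$ with all in- and out-degrees equal to $d$.
\end{lemma}
\begin{proof}
By the max-flow min-cut theorem it is enough that, for all $X,Y\subseteq V$, the number $e(X,Y)$ of arcs from $X$ to $Y$ is at least $d(|X|+|Y|-n)$. This bound equals $d(|J|-|S|)$, where $J=X\cap Y$ and $S=V\setminus(X\cup Y)$.

Suppose it fails. Then $J$ spans fewer than $d|J|$ arcs, so by Tur\'an's theorem it contains an independent set $I\neq\emptyset$ with $|I|\geq|J|/(2d+1)$. Delete $S$, and from each arc from $X$ to $Y$ delete an end outside $I$. We have deleted at most $d|J|<t|I|$ vertices, so at least two remain. A walk from $I$ now stays in $X\setminus Y$ after its first step. Hence what remains is not strongly connected and has width at least $|I|$, a contradiction.
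\end{proof}

Given $P,Q\subseteq V$, a {\em link} is a path with one or two vertices that starts in $P$ and ends in $Q$. Fix a largest family of disjoint links. We call its members the links {\em of} $(P,Q)$ and write $r(P,Q)$ for their number. Vertices outside $P\cup Q$ are {\em exceptional}. The pairs $(\emptyset,V)$ and $(V,\emptyset)$ are {\em trivial}.

\begin{lemma}\label{cont}
There is a family of pairs $(P,Q)$, called {\em containers} and including the trivial pairs, such that:
\begin{description}
\item[(a)] Every $A\subseteq V$ has a container with $P\subseteq N^+(A)$ and $Q\cap A=\emptyset$.
\item[(b)] Each container has at most $\g\, r(P,Q)$ exceptional vertices.
\item[(c)] $\sum e^{-\g r(P,Q)}\leq e^{-1/\g}$, the sum being over the non-trivial containers. In particular each of these has $r(P,Q)\geq\g^{-2}$.
\end{description}
\end{lemma}
\begin{proof}
Fix $s\geq t$. Let ${\cal H}$ be the class of partial functions $V\to\{0,1\}$ that are undefined on at most $s$ vertices and have no arc from a 1 to a 0. A class {\em shatters} $J$ if every function $J\to\{0,1\}$ is the restriction of one of its members.

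Suppose that ${\cal H}$ shatters $J$, where $|J|\geq2$. Give the vertices of $J$ distinct $\ell$-bit codes. Using each bit and its complement, we get $2\ell$ members of ${\cal H}$, all defined on $J$, such that each ordered pair in $J$ has values $(1,0)$ under one of them. Delete the vertices on which any of them is undefined. Now no vertex of $J$ reaches another, and so $|J|\leq2\ell s/t$. Thus ${\cal H}$ shatters at most $(n+1)^{2\ell s/t}$ sets.

We next use the disambiguation argument of Alon, Hanneke, Holzman and Moran \cite{AHHM}. For ${\cal H}'\subseteq{\cal H}$ let ${\rm sh}({\cal H}')$ be the number of sets it shatters, and let ${\cal H}'_{v,i}$ consist of its members with value $i$ at $v$. Then
$${\rm sh}({\cal H}')\geq{\rm sh}({\cal H}'_{v,0})+{\rm sh}({\cal H}'_{v,1}).$$
Indeed, neither subclass shatters a set containing $v$, and if both shatter $J$ then ${\cal H}'$ shatters $J\cup\{v\}$.

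Given $f\in{\cal H}$, start with ${\cal H}'={\cal H}$ and go through $V$ in a fixed order. At $v$, take the $i$ with the larger ${\rm sh}({\cal H}'_{v,i})$, preferring 0 in a tie. If $f(v)=1-i$, then record $v$, output $1-i$ and replace ${\cal H}'$ by ${\cal H}'_{v,1-i}$. Otherwise output $i$. The output is a total function extending $f$, and it is determined by the recorded set. Each record at least halves ${\rm sh}({\cal H}')$, which stays positive as $f\in{\cal H}'$. So there are at most $3\ell^2s/t$ records, and at most $e^{3\ell^3s/t}$ possible outputs.

Now take $A\subseteq V$. If $A=\emptyset$ or $N^+(A)=V$, a trivial pair satisfies (a). Otherwise put
$$Y=N^+(A),\quad X=\{v:N^+(v)\subseteq Y\}\supseteq A,\quad S=Y\setminus X,\quad I=X\setminus Y,$$
and $s=|S|$. There is no arc from $X$ to $V\setminus Y$. So $D-S$ is either a single vertex or not strongly connected, and in it no vertex of $I$ reaches another. In both cases $s\geq t\max\{1,|I|\}$.

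The function equal to 1 on $X\cap Y$ and to 0 on $V\setminus Y$ lies in ${\cal H}$. Its extension gives a set $U$ with $X\cap Y\subseteq U\subseteq Y$. For given $s$ there are at most $e^{4\ell^3s/t}$ possibilities for $(U,I)$. Let $U'=V\setminus(U\cup I)$, and fix a maximal matching of arcs from $U$ to $U'$, depending only on $(U,I)$.

{\bf Case 1}: The matching has at least $\g s/20$ arcs. Take $(P,Q)=(U,U')$. Then $r(P,Q)\geq\g s/20$.

{\bf Case 2}: It has fewer. Let $W$ consist of $I$ and the matched vertices, so $|W|\leq\g s/8$. Every arc from $U\cup I$ to $V\setminus U$ meets $W$. Take
$$P=U\cup N^+(W\cap X),\qquad Q=U'\cup N^-(W\setminus Y).$$
Given $(U,I)$, there are at most $4^{|W|}\leq e^{\g s/5}$ such pairs. Consider $v\in S\setminus W$. If $v\in U$, then $v$ has an out-neighbor outside $Y$. This neighbor lies in $W$, so $v\in Q$. If $v\in U'$, then $v$ has an in-neighbor in $X$. This neighbor lies in $W$, so $v\in P$. Hence $r(P,Q)\geq|P\cap Q|\geq s/2$.

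In both cases $P\subseteq Y$ and $Q\cap X=\emptyset$, which gives (a). The exceptional vertices lie in $I$, and $|I|\leq s/t$, which gives (b). The sum in (c) is at most
$$\sum_{t\leq s\leq n}e^{4\ell^3s/t}\left(e^{-\g^2s/20}+e^{\g s/5-\g s/2}\right)\leq ne^{-\g^2t/30}\leq e^{-1/\g}.\qedhere$$
\end{proof}

\section{Switches}\label{switches}
A {\em switch} consists of two families $\cL,\cL'$, each of $k\geq2$ disjoint paths, that cover the same vertices and have the following ends. The paths of $\cL$ run from $a_i$ to $b_i$, $1\leq i\leq k$. Those of $\cL'$ run from $a_1$ to $b_2$, from $a_2$ to $b_1$, and from $a_i$ to $b_i$ for $i\geq3$. The first path of $\cL$ is the {\em handle} and the others are the {\em rails}.

Suppose that the rails lie along one cycle and the handle lies along another, disjoint from it. Replacing $\cL$ by $\cL'$ then merges the two cycles. Switches play the part of the comparators used for expanders in \cite{HMMP,Mu}. We have to find them with no expansion hypothesis.

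An {\em alternating cycle} is an undirected cycle of arcs in which each vertex is the tail of both its arcs or the head of both.

\begin{lemma}\label{alt}
A digraph with $f$ vertices, $1\leq f\leq n$, and at least $\ell^2f$ arcs has alternating cycles of lengths $2\ell$ and $2\ell+2$.
\end{lemma}
\begin{proof}
Some bipartition has a quarter of the arcs going from its first side to its second. By the theorem of Bondy and Simonovits \cite{BS}, a graph with $f$ vertices and more than $100kf^{1+1/k}$ edges has a cycle of length $2k$. For $k\geq\ell$ we have $f^{1/k}\leq2$.
\end{proof}

Let $\eta=\ell^{-7}$ and $h=\ell^8$. In the next proof we stop counting walks at the first length at which they become too concentrated. This is in the spirit of the admissible paths of Conlon, Janzer and Lee \cite{CJL}.

\begin{lemma}\label{switch}
Let $F$ be a subdigraph of $G$ with $f\geq1$ vertices and at least $(1-17\eta)df$ arcs. Then $F$ contains a switch with at most $h$ vertices.
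\end{lemma}
\begin{proof}
Let $k=\ell+1$. We will find two disjoint alternating cycles. The first has arcs $u_iv_i$ and $u_iv_{i+1}$, with $i$ taken mod $k$. The second has arcs $y_iz_i$ and $y_{i+1}z_i$, with $i$ taken mod $k-1$. We will also find disjoint paths $T_i$ from $v_i$ to $y_i$, for $1\leq i<k$, that otherwise avoid both cycles. Then
\begin{align*}
\cL&=\{u_iT_iz_i:\ i\leq k-1\}\cup\{u_kv_k\},\\
\cL'&=\{u_iT_{i+1}z_i:\ i\leq k-2\}\cup\{u_{k-1}v_k,\ u_kT_1z_{k-1}\}
\end{align*}
is a switch, in which the last two paths exchange their ends.

Put $\eps=\ell^{-5}$, $M=\ell^6$, $\theta=\ell^{-22}$ and $\lambda_j=\theta e^{-\eps j}$. Neighborhoods and walks are taken in $F$, and norms are Euclidean.

{\bf Choosing a length.} We define vectors $g_j(x)\in{\mathbb R}^{V(F)}$, with entries $g_j(x,y)$. Let $g_0(x)$ be the indicator of $x$. For $j\geq1$ let
$$\hat g_j(x)=\frac1d\sum_{x'\in N^+(x)}g_{j-1}(x').$$
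The vertex $x$ {\em dies} at the first time $j\geq1$ with $\|\hat g_j(x)\|^2\geq\lambda_j$. Put $g_j(x)=\hat g_j(x)$ before that time, and $g_j(x)=0$ from that time on. Thus
\begin{equation}\label{norm}
\|g_j(x)\|^2\leq\lambda_j\qquad(j\geq1).
\end{equation}
Give each walk of length $j$ the weight $d^{-j}$. Call a walk $x_0,\ldots,x_j$ {\em live} if no $x_i$ has died by time $j-i$. Then $g_j(x,y)$ is the total weight of the live walks of length $j$ from $x$ to $y$. Initial and final segments of a live walk are live.

The walks of length $j$ with a given vertex in a given position have total weight at most 1. So each step loses weight at most $17\eta f$, and the walks of length $M$ have total weight at least $(1-17\eta M)f$. If at most $f/(5M)$ vertices died by time $M$, the live ones among these walks would have weight at least $f/2$. Some $g_M(x)$ would then have entries summing to at least $1/2$. This gives $\|g_M(x)\|^2\geq1/(4n)>\lambda_M$, contrary to (\ref{norm}).

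So at least $f/(5M^2)$ vertices die at the same time $s\leq M$. For $j\geq1$ we have $\|\hat g_j(x)\|^2\leq1/d$, and $1/d<\lambda_3$. Hence $s\geq4$. Write $\lambda=\lambda_s$.

{\bf The first cycle.} Let $u$ die at time $s$. Then $\hat g_s(u)$ has squared norm at least $\lambda$. It is the mean of $d$ vectors of squared norm at most $e^\eps\lambda$, namely the $g_{s-1}(v)$ for $v\in N^+(u)$, padded with zero vectors. Their mean squared distance from $\hat g_s(u)$ is therefore at most $2\eps\lambda$. So at least $d/2$ arcs $uv$ satisfy
$$\|g_{s-1}(v)-\hat g_s(u)\|\leq2\sqrt{\eps\lambda}.$$
Over all such $u$ there are at least $df/(10M^2)\geq\ell^2f$ of these arcs. Lemma \ref{alt} gives the first cycle among them. Put $\phi=\hat g_s(u_1)$. Following the cycle, we see that
$$\lambda\leq\|\phi\|^2\leq e^\eps\lambda,\qquad \|g_{s-1}(v_i)-\phi\|\leq2k\sqrt{\eps\lambda}\quad(1\leq i\leq k).$$

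Let $\psi_i=g_{s-2}(v_i)$ and $\chi(y)=\frac1d\sum_{z\in N^+(y)}\phi(z)$. All degrees are at most $d$, so $\|\chi\|\leq\|\phi\|$. Removing the last step of a live walk leaves a live walk, so
$$\langle\psi_i,\chi\rangle\geq\langle g_{s-1}(v_i),\phi\rangle\geq(1-3k\sqrt\eps)\lambda.$$
As $\|\psi_i\|^2\leq e^{2\eps}\lambda$, it follows that
\begin{equation}\label{close}
\|\psi_i-\chi\|^2\leq7k\sqrt\eps\,\lambda,\qquad \|\chi\|^2=(1+o(1))\lambda.
\end{equation}

{\bf The second cycle.} Call $y$ {\em $i$-fragile} if some set $W$ of at most $h$ vertices, containing neither $v_i$ nor $y$, meets every walk of length $s-2$ from $v_i$ to $y$. In that case
$$\psi_i(y)\leq\sum_{j=1}^{s-3}\sum_{x\in W}g_j(v_i,x)\,g_{s-2-j}(x,y).$$
Apply Cauchy--Schwarz, extend the inner sum to all $x$, and sum over $y$. By (\ref{norm}),
$$\sum_{y\ i\text{-fragile}}\psi_i(y)^2\leq hM\sum_{j=1}^{s-3}\lambda_j\lambda_{s-2-j}\leq2hM^2\theta\lambda.$$
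Let $B$ be the set of vertices that are not $i$-fragile for any $i$. With (\ref{close}) we get
$$\sum_{y\notin B}\chi(y)^2\leq2k\left(7k\sqrt\eps+2hM^2\theta\right)\lambda=o(\lambda).$$
So if $F'$ consists of the arcs of $F$ with tail in $B$, then
\begin{equation}\label{dense}
\sum_{yz\in F'}\chi(y)\phi(z)=d\sum_{y\in B}\chi(y)^2\geq d\lambda/2.
\end{equation}
We claim that some non-empty set $J$ spans at least $2\ell^2|J|$ arcs of $F'$. If not, repeatedly delete a vertex of least total degree and assign its remaining arcs to it. Each vertex is assigned at most $4\ell^2$ arcs. Apply Cauchy--Schwarz separately to the arcs assigned to their tails and to those assigned to their heads. This bounds the left side of (\ref{dense}) by $4\ell\sqrt d\,\|\chi\|\|\phi\|<d\lambda/2$, a contradiction.

Deleting the first cycle removes at most $4k|J|$ of the arcs spanned by $J$. Lemma \ref{alt} now gives the second cycle, with every $y_i\in B$. Finally choose the paths $T_i$ one at a time, each of length at most $M$. We never have to avoid more than $4k+kM\leq h$ vertices, and $y_i$ is not $i$-fragile, so this is possible.
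\end{proof}

A {\em gadget} is a switch in which each rail has been extended by one {\em spare arc} at each end, using distinct new vertices.

\begin{lemma}\label{gadgets}
$G$ contains gadgets $\Gamma_v^+,\Gamma_v^-$, for $v\in V$, such that the handle of $\Gamma_v^+$ starts at $v$ and the handle of $\Gamma_v^-$ ends at $v$. Each has at most $d$ vertices, and each vertex lies in at most $d^2$ of them.
\end{lemma}
\begin{proof}
We first show that if $X\neq\emptyset$ and $|W|\leq\eta|X|$, then $G-W$ has a switch with at most $3h$ vertices whose handle starts in $X$.

Let $B_j$ be the set reached from $X\setminus W$ in at most $j$ steps in $G-W$. For some $j\leq\ell/\eta=h$ we have $|B_{j+1}|\leq(1+\eta)|B_j|$. Put $B=B_j$. Since $|W|\leq2\eta|B|$, at most $3\eta d|B|$ arcs of $G$ leave $B$. So at most $6\eta|B|$ vertices of $B$ have fewer than $d/2$ in-neighbors in $G[B]$. Discard them, and remove switches from the rest of $G[B]$ one at a time. Lemma \ref{switch} applies as long as the removed switches cover at most $\eta|B|$ vertices, so we obtain at least $\eta|B|/h$ disjoint switches.

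By averaging, some $a\in B$ sends arcs of $G$ to the starts of at least $\eta d/(2h)>h+1$ of their handles. A shortest path in $G[B]$ from $X$ to $a$ has at most $h+1$ vertices, so it misses one of these switches. Extend the handle of that switch backwards along the path, in both $\cL$ and $\cL'$. This proves the assertion.

Now assign switches to vertices in phases. Let $X$ be the current set of vertices without a switch, and let $N$ be its size at the start of the phase. Let $W$ be the set of vertices used at least $6h/\eta$ times in this phase. Then $|W|\leq\eta N/2$, so we can continue until $|X|<N/2$. After at most $\ell+1$ phases every vertex starts the handle of a switch, and each vertex has been used $O(\ell^{16})$ times. Reversing all arcs gives the switches for the $\Gamma_v^-$.

Finally add spare arcs from $G$ greedily. The number of gadgets containing a vertex grows to at most $(2d+1)O(\ell^{16})\leq d^2$.
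\end{proof}

A set $U$ {\em splits} an arc if it contains exactly one of its ends. It splits a gadget if it splits one of the gadget's arcs. Let $\nu(U)$ be the size of a largest matching of arcs of $D$ leaving $U$. By K\"onig's theorem at most $d\nu(U)$ arcs of $G$ leave $U$. Since $G$ is regular, the same number enter $U$. Hence
\begin{equation}\label{split}
U\mbox{ splits at most }2d^3\nu(U)\mbox{ gadgets.}
\end{equation}

\section{Building the Hamilton cycle}\label{ham}
{\bf Proof of Theorem \ref{th1}}\\
We will select a sparse family of disjoint gadgets and run one cycle through all their rails. We then cover the other vertices by cycles, each containing a handle. Let
$$p=d^{-13},\qquad K=2d^{14},\qquad q=1/(14\ell+2).$$
Make the following independent random choices. Each of the $2n$ gadgets is {\em picked} with probability $p$. Each vertex $v$ gets a uniform {\em time} $\tau(v)\in\{1,\ldots,K\}$ and a uniform {\em label} in $\{0,1,\ldots,14\ell,*\}$.

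A picked gadget is {\em active} if it meets no other picked gadget. Each gadget meets at most $d^3$ gadgets, so it is active with probability at least $p/2$. Let $R_i$ be the set of vertices with label $i$ that lie in no picked gadget. Any one or two given vertices lie in $R_i$ with probability at least $q^2/2$.

Let $\xi$ be a sum of indicator variables that can be partitioned into $\Delta$ classes, each mutually independent. H\"older's inequality gives $\E e^{\pm\xi/\Delta}\leq\exp((e^{\pm1}-1)\E\xi/\Delta)$, as in Janson \cite{Ja}. So for $x\geq0$,
\begin{equation}\label{conc}
\tfrac12\E\xi-x\leq\xi\leq2\E\xi+x\qquad\mbox{with probability at least }1-2e^{-x/\Delta}.
\end{equation}
Our sums will range over distinct gadgets or over disjoint sets of at most two vertices. Each indicator then shares random choices with fewer than $d^7$ others, so we may take $\Delta=d^7$. In particular, \whp\ some gadget is active.

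Apply (\ref{conc}) with $x=2\g d^7r$, where $r=r(P,Q)$, and take a union bound using Lemma \ref{cont}(c). We find that \whp\ every container has the following properties.
\begin{description}
\item[(P1)] For each $i$, at least $q^2r/5$ of its links lie in $R_i$.
\item[(P2)] $P$ splits at most $r/d$ arcs of active gadgets that are spare or lie on rails.
\end{description}
For (P2), note that $\nu(P)\leq2r$ by Lemma \ref{cont}(b). So by (\ref{split}), $P$ splits at most $8pd^3r+x\leq r/d^2$ picked gadgets, and each gadget has at most $d$ of the arcs in question.

We use Hall's theorem in the following form. Take some disjoint paths, called {\em pieces}; single vertices are allowed. A {\em join} from one piece to another, or to itself, is an arc of $D$ from the last vertex of the former to the first vertex of the latter. We will permit certain joins, and give certain pieces a dummy loop. Given a set $X$ of pieces, let $Y$ be the set reached from $X$ by one permitted join or dummy loop. Call the members of $X\setminus Y$ {\em sources} and those of $Y\setminus X$ {\em sinks}. If no $X$ has more sources than sinks, then the permitted joins and dummy loops contain disjoint cycles covering all the pieces.

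Two observations will be used throughout. A piece with a dummy loop is never a source. Also, suppose that a link consists of single-vertex pieces, starts in $Y$, ends outside $X$, and that its arc, if it has one, is permitted. Then the link contains a sink.

The next lemma uses repeated cycle covers, as in the algorithm of Frieze, Galbiati and Maffioli \cite{FGM}.

\begin{lemma}\label{main}
Assume (P1), (P2) and that some gadget is active. Then there is a cycle $C^*$ that has every rail of every active gadget as a subpath, and avoids $R_*$ and the handles of the active gadgets.
\end{lemma}
\begin{proof}
First let the pieces be the extended rails of the active gadgets and the vertices of $R_0$. Permit all joins, and give each vertex of $R_0$ a dummy loop. Given $X$, take a container $(P,Q)$ for the set of last vertices of its pieces, and let $r=r(P,Q)$. A source is an extended rail that starts outside $P$ and ends outside $Q$. Either $P$ splits one of its arcs or its last vertex is exceptional. So there are at most $r/d+\g r$ sources, while (P1) gives at least $q^2r/5$ sinks. Hall's theorem applies. Discarding the cycles inside $R_0$, we get disjoint cycles that contain all the extended rails. Each has at least two spare arcs.

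We now merge these cycles in rounds, using $R'=R_{2j-1}$ and $R''=R_{2j}$ in round $j$. Suppose that there are $c\geq2$ cycles, each with at least two spare arcs. Delete a spare arc $u_iv_i$ from the $i$th cycle, leaving a path $\pi_i$ from $v_i$ to $u_i$.

We color exactly $\lceil c/10\rceil$ of these paths red and the others blue, subject to the following condition. For any containers $(P',Q')$ and $(P'',Q'')$, with $r=r(P',Q')+r(P'',Q'')$,
\begin{equation}\label{color}
|\{i\mbox{ red}:u_i\in P'\setminus P''\}|\leq|\{i\mbox{ blue}:u_i\in P'\setminus P''\}|+4\g r.
\end{equation}
To do so, first color each path red independently with probability $1/4$. By (\ref{conc}), with $\Delta=1$ and $x=2\g r$, and by Lemma \ref{cont}(c), \whp\ (\ref{color}) holds whenever $r>0$. With probability at least $1/6$ there are at least $c/10$ red paths. Fix such an outcome and recolor the surplus red paths blue. If $r=0$ then $P'\setminus P''$ is $\emptyset$ or $V$, and (\ref{color}) holds because $\lceil c/10\rceil\leq c/2$.

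Let the pieces be the paths $\pi_i$ and the vertices of $R'\cup R''$. Permit the joins
\begin{center}
from a red path or a vertex of $R'$ to a blue path or a vertex of $R'$,\\
from a blue path or a vertex of $R''$ to a red path or a vertex of $R''$.
\end{center}
Give a dummy loop to every piece except the red paths.

Given $X$, take a container $(P',Q')$ for the last vertices of those pieces of $X$ that are red or in $R'$. Take $(P'',Q'')$ likewise for those that are blue or in $R''$. Call $i$ {\em regular} if neither $P'$ nor $P''$ splits $u_iv_i$, and $u_i$ is exceptional for neither container. By (P2), all but $2r/d$ indices are regular.

A source $\pi_i$ is red and has $u_i\notin Q'$ and $v_i\notin P''$. If $i$ is regular, this gives $u_i\in P'\setminus P''$. On the other hand, a regular blue $\pi_i$ with $u_i\in P'\setminus P''$ has $v_i\in P'$ and $u_i\in Q''$, so it is a sink. By (\ref{color}), the sources outnumber the blue sinks by at most $5r/d$. But (P1) gives at least $q^2r/5\geq5r/d$ further sinks in $R'\cup R''$. So Hall's theorem applies.

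Discard the resulting cycles that lie inside $R'\cup R''$, and restore the arc $u_iv_i$ to each blue path that uses its dummy loop. Along every other cycle the paths $\pi_i$ alternate in color. So every cycle contains a blue path and again has at least two spare arcs. There are at most $0.9c$ cycles, and no rail has been broken. After at most $7\ell$ rounds one cycle remains.
\end{proof}

\begin{lemma}\label{rest}
{\bf Whp}, for every $C^*$ as in Lemma \ref{main}, the vertices outside $C^*$ can be partitioned into cycles, each having the handle of an active gadget as a subpath.
\end{lemma}
\begin{proof}
Let the pieces be the handles of the active gadgets, together with all other vertices outside $C^*$. Call the latter {\em ordinary}; they include $R_*$. Permit all joins, except that a join $uv$ between ordinary vertices must have $\tau(u)<\tau(v)$. There are no dummy loops. Every cycle of permitted joins contains a handle, so it remains to check Hall's condition.

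Fix $X$, and let $\beta$ be the number of sinks. For $0\leq j\leq K$, let $A_j$ consist of the last vertices of the handles in $X$ and the ordinary vertices in $X$ of time at most $j$. Take a container $(P_j^0,Q_j^0)$ for $A_j$, with $r_j$ links. Let $E$ be the set of vertices that are exceptional for at least one of these containers, and put
$$P_j=\bigcup_{i\leq j}P_i^0,\qquad Q_j=\bigcup_{i\geq j}Q_i^0,\qquad Z=P_K\cap Q_0,$$
$$\Phi=|Z|+\sum_{j=0}^K r_j,\qquad x=2\g d^7\Phi.$$
The $P_j$ increase and the $Q_j$ decrease. Also $P_j\cup Q_j\cup E=V$ and $|E|\leq x$. Since $P_j\subseteq N^+(A_j)$ and $Q_j\cap A_j=\emptyset$, we have two rules.
\begin{itemize}
\item An ordinary vertex of time $j$ is in $Y$ if it lies in $P_{j-1}$, and is outside $X$ if it lies in $Q_j$.
\item A handle is in $Y$ if it starts in $P_K$, and is outside $X$ if it ends in $Q_0$.
\end{itemize}
If $\Phi=0$ then the containers are all the same trivial pair, and there are no sources. So assume that $\Phi>0$. Then $\Phi\geq\g^{-2}$, because either some container is non-trivial or $Z=V$.

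Below we apply (\ref{conc}), with this $x$, to five sums. Each is specified by the sequence of containers alone. By Lemma \ref{cont}(c), the probability that (\ref{conc}) fails for one of these sums, for some sequence with $\Phi>0$, is at most
$$10\sum e^{-2\g\Phi}\leq10e^{-1/\g}3^{K+1}=o(1).$$
So we may assume that it always holds. Implied constants below are absolute.

{\bf Step 1: Ordinary sources.} An ordinary source $v\notin E$ of time $j$ lies in neither $P_{j-1}$ nor $Q_j$. So it lies in $Q_{j-1}$ and in $P_j$. Thus $v\in Z$, and $\tau(v)$ is the first index $i$ with $v\in P_i$. The expected number of vertices with this property is at most $|Z|/K$. Hence
\begin{equation}\label{ord}
\mbox{there are at most $2|Z|/K+2x$ ordinary sources.}
\end{equation}

{\bf Step 2: The error $x$ is small.} Take $j$ with $r_j$ largest. At least $r_j-|Z|-x$ links of $(P_j^0,Q_j^0)$ avoid $Z\cup E$. Each is an arc $uv$ with $u\in P_0$ and $v\in Q_K$. It contains a sink if $u,v\in R_*$ and $\tau(u)<\tau(v)$, an event of probability at least $q^2/5$. So $\beta\geq q^2(r_j-|Z|-x)/10-x$, and therefore $\Phi=O(K\ell^2)(|Z|+\beta+x)$. Now $K\ell^2\leq d^{15}$ and $x=2d^{-33}\Phi$. It follows that
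\begin{equation}\label{err}
x=O(d^{-18})(|Z|+\beta)=O\left(\frac{p|Z|+\beta}{d^5}\right).
\end{equation}

{\bf Step 3: A cut that splits few gadgets.} Write $K=2bL$, with $b=d^4$ and $L=d^{10}$. The $b$ sets $P_{j+L}\setminus P_{j-L}$, for $j=L,3L,\ldots,K-L$, are disjoint subsets of $Z\cup E$. Fix a $j$ for which this set has size at most $|Z|/b+x$, and let $U=P_j$.

Take a largest matching of arcs leaving $U$, and drop the arcs that meet $E$ or $P_{j+L}\setminus P_{j-L}$. At least $\nu(U)-|Z|/b-2x$ arcs $uv$ remain, and each has $u\in P_{j-L}$ and $v\in Q_{j+L}$. Such an arc contains a sink if $u,v\in R_*$ and
$$j-L<\tau(u)\leq j<\tau(v)\leq j+L.$$
This has probability at least $q^2/(8b^2)$. Hence $\nu(U)\leq|Z|/b+O(\ell^2b^2)(\beta+x)$. Let $\sigma$ be the number of picked gadgets split by $U$. By (\ref{split}) and (\ref{err}),
\begin{equation}\label{sigma}
\sigma\leq4pd^3\nu(U)+x=O\left(\frac{p|Z|+\beta}{d}\right).
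\end{equation}

{\bf Step 4: Handles.} A handle that is a source starts outside $P_K$, and so outside $U$. It ends outside $Q_0$, and so in $U\cup E$. Hence at most $\sigma+x$ handles are sources.

Associate with $v\in Z$ the gadget $\Gamma_v^-$ if $v\in U$, and the gadget $\Gamma_v^+$ otherwise. At least $p|Z|/4-x$ of these gadgets are active. Consider an active one that is not split by $U$ and whose handle does not end in $E$. If $v\in U$, the handle ends at $v\in Q_0$ and starts in $U\subseteq P_K$. If $v\notin U$, it starts at $v\in P_K$ and ends outside $U\cup E$, and so in $Q_0$. In both cases it is a sink. Therefore
$$\beta\geq p|Z|/4-\sigma-2x.$$
With (\ref{err}) and (\ref{sigma}), this gives $p|Z|=O(\beta)$. Since $2/K=p/d$, the total number of sources is, by (\ref{ord}), at most
$$\frac{p|Z|}{d}+\sigma+3x=O(\beta/d),$$
which is at most $\beta$.
\end{proof}

Fix an outcome for which Lemmas \ref{main} and \ref{rest} both apply. Take a cycle given by Lemma \ref{rest}, choose one handle on it, and replace $\cL$ by $\cL'$ in the corresponding switch. This merges the cycle into $C^*$. The active gadgets are disjoint, so the handles and rails of the others are undisturbed. Doing this once for each cycle produces a Hamilton cycle.\hfill$\Box$

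\section{Adding random arcs}\label{random}
{\bf Proof of Theorem \ref{th2}}\\
(a) Write $\rho=\rho(H)$, and now let $t=(\log n)^C$. By monotonicity we may add each arc independently with probability $p$, provided that \whp\ at most $m$ arcs are added. If $\rho\leq t\log^2n$ then $m\geq n\log n$, and we can take $p=1.2\ln n/n$. The random arcs alone are then Hamiltonian \whp, see Frieze \cite{F}. So assume that $\rho>t\log^2n$, and take $p=t\log^2n/(\rho n)$. Note that $\alpha\leq n/\rho$.

We claim that \whp\ the following holds. If $J\neq\emptyset$ is independent in $H$, and $S$ is disjoint from $J$ with $|S|\leq3t|J|$, then $J$ reaches more than $n/2$ vertices in $D-S$.

Fix $J$ and $S$, and note that $|S|\leq n/6$. We grow a set $A$ of reached vertices. It starts as $N_H^+(J)\setminus S$, which has size at least $\rho|J|/2$. While $|A|\leq n/2$, the set $B$ of vertices outside $A\cup S$ has size at least $n/3$. By Tur\'an's theorem, at most $(\rho/10+1)\alpha\leq n/6$ of its vertices have fewer than $\rho/20$ out-neighbors in $H[B]$. Expose the random arcs leaving a vertex of $A$ that has not yet been examined. With probability at least $pn/12$, one of them ends at one of the other vertices of $B$. We then add at least $\rho/20$ vertices to $A$, and call the trial a success.

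If we run out of unexamined vertices with $|A|=a\leq n/2$, then $a\geq\rho|J|/2$, and at most $20a/\rho$ of the first $a$ trials succeeded. By Chernoff's bound and a sum over $a$, this has probability at most $n\exp(-t|J|\log^2n/200)$. There are at most $(n+1)^{4t|J|}$ choices of $J$ and $S$ with a given $|J|$, so the claim follows. It also holds with all arcs reversed.

Suppose now that $D-S$ is not strongly connected, has width $w$, and $|S|<tw$. Then $D-S$ has disjoint independent sets $J_1,J_2$, each of size at least $w/3$, with no path from $J_1$ to $J_2$. (Use two single vertices if $w=1$, and otherwise split $w$ mutually unreachable vertices evenly.) But more than $n/2$ vertices are reached from $J_1$, and more than $n/2$ reach $J_2$, a contradiction. So \whp\ $D$ is $t$-tough, and Theorem \ref{th1} applies.

(b) Partition the vertices into classes $B_1,B_2,I,A$, in this order, with $|I|=\alpha$, $|A|=\delta+1$ and $|B_1|,|B_2|$ as equal as possible. Let $H$ have all arcs inside each of $B_1,B_2,A$, and all arcs from an earlier class to a later one. Its minimum in- or out-degree is $\delta$ and its independence number is $\alpha$.

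A Hamilton cycle has $|I|+|A|$ arcs with tail in $I\cup A$. Those that belong to $H$ have distinct heads in $A$, so at least $\alpha$ of them belong to $R$. Now $H$ misses at least $|B_1||B_2|\geq n^2/10$ arcs, and at most $3\delta n$ of these have their tail in $I\cup A$. So the expected number of such arcs in $R$ is at most $30m\delta/n=o(\alpha)$, and Markov's inequality completes the proof.\hfill$\Box$

\medskip
{\bf Remark} We have made no attempt to reduce the exponent $C$. We do not know whether constant toughness is enough in Theorem \ref{th1}. That statement would contain Chv\'atal's conjecture.

\end{document}
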